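\documentclass[12pt,leqno]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{lem}{Lemma}[section]
\newtheorem{pro}[lem]{Proposition}
\newtheorem{defi}[lem]{Definition}
\newtheorem{thm}[lem]{Theorem}
\newtheorem{cor}[lem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bF}{\mathbb F}
\newcommand{\bG}{\mathbb G}
\newcommand{\bY}{\mathbb Y}
\renewcommand{\H}{\mathcal H}
\newcommand{\cE}{\mathcal E}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cL}{\mathcal L}
\newcommand{\cS}{\mathcal S}
\newcommand{\cX}{\mathcal X}
\renewcommand{\d}{\partial}
\newcommand{\sm}{\setminus}
\newcommand{\eps}{\varepsilon}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{Existence of sliding minimal sets\\ without an access condition}
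\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\bf Abstract.}
We solve the two-dimensional sliding Plateau problem in $\R^n$ for every boundary made of finitely many disjoint closed curves of class $C^{1+\alpha}$, when the initial set has finite topology, for instance when it is a compact surface or a finite complex. For such initial sets this removes the convexity-type assumption of David and Labourie. Singularities of type $\bY$ along the boundary are allowed, and we control their topology with an accessibility theorem for groups.

\medskip\noindent{\bf Key words.} Sliding Plateau problem, minimal sets, tangent cones, acylindrical accessibility.

\tableofcontents

\section{Introduction}\label{S1}

Let $\Gamma\subset\R^n$, $n\ge3$, be a finite union of disjoint simple closed curves $\Gamma_l$ of class $C^{1+\alpha}$, $\alpha>0$, and let $E_0\subset\R^n$ be compact. A \emph{sliding deformation} of $E_0$ is a continuous family of mappings $\varphi_t:E_0\to\R^n$, $0\le t\le1$, such that
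\[
\varphi_0=\id,\qquad \varphi_t(E_0\cap\Gamma)\subset\Gamma\ \text{ for all }t,\qquad \varphi_1\text{ is Lipschitz}.
\]
The sets $\varphi_1(E_0)$ are the \emph{competitors}, and form a class $\cE=\cE(E_0,\Gamma)$. Fix an $\alpha$-H\"older function $f$ on $\R^n$ that lies between two positive constants (the main case is $f=1$), and put
\[
J(F)=\int_F f\,d\H^2,\qquad m_0=\inf\{J(F):F\in\cE\}.
\]
The sliding Plateau problem of David \cite{Da3} asks whether $m_0$ is attained.

David and Labourie \cite{DL} proved that it is, for $f=1$, when $\Gamma$ has what they call good access to the complement of its convex hull. In $\R^3$ this forces $\Gamma$ to lie on the boundary of its convex hull, so every knotted curve is excluded. They expressed the hope that the condition is unnecessary. Here is our main result.

\begin{thm}\label{t1}
Let $\Gamma\subset\R^n$ be any finite union of disjoint simple closed curves of class $C^{1+\alpha}$. Let $E_0\subset\R^n$ be a compact set such that
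\begin{equation}\label{1a1}
\begin{gathered}
\text{$E_0$ is locally connected, and each of its components}\\
\text{has a finitely generated fundamental group.}
\end{gathered}
\end{equation}
Then there is a set $F\in\cE(E_0,\Gamma)$ with $J(F)=m_0$.
\end{thm}

Condition \eqref{1a1} holds for every topologically embedded compact manifold or finite complex, and for every compact neighborhood retract. Nothing is required of the dimension or measure of $E_0$, or of the way it meets $\Gamma$. One consequence is that the problem of Rad\'o and Douglas always has a solution when area is counted without multiplicity.

\begin{cor}\label{c1}
Let $\Sigma$ be a compact smooth surface, orientable or not, and $\gamma:\d\Sigma\to\Gamma$ a biLipschitz homeomorphism. Among the Lipschitz maps $g:\Sigma\to\R^n$ whose restriction to $\d\Sigma$ is homotopic to $\gamma$ in $\Gamma$, there is one that minimizes $\H^2(g(\Sigma))$.
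\end{cor}

The theorem of \cite{DL} allows every compact $E_0$, whereas we assume \eqref{1a1}. Theorem~\ref{t10} contains both results and weakens \eqref{1a1}. We do not settle the case where $\Gamma$ is arbitrary and $E_0$ has infinite topology, and we say nothing about dimensions larger than $2$.

\medskip
A convexity assumption already appears in Morgan's existence theorem for size minimizing currents \cite{Mo}. Fang \cite{Fa} treated a sliding problem in $\R^3$ where the boundary is a smooth surface. As in \cite{DL}, we start from a weak limit $E$ of a minimizing sequence, a method that comes from \cite{DGM,DDG} and, for sliding boundaries, from \cite{La}. The set $E$ is minimal but need not be a competitor, and the task is to map a neighborhood of $E$ into $E$. This is done in \cite{DL} with the regularity theorems of \cite{Ta,Da1,Da2,Da5}. These leave out the case where $E$ looks like a cone of type $\bY$ whose spine is tangent to $\Gamma$, and good access serves to forbid that case. De Lellis and Glaudo \cite{DG} recently classified the minimal cones of $\R^3$ that contain the boundary line. This $\bY$ is one of them, and the topology of $E$ near it is still unknown.

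We do not determine that topology. Near such a point $E$ consists of three flat wings attached to a thin core around $\Gamma$. We cut the core into countably many boxes, and call a box a \emph{defect} if one of the wings cannot be homotoped onto $\Gamma$ inside the box. The main observation is that a set of finite topology cannot make use of too many defects in a row. If there were many, a theorem of Sela \cite{Se} and Weidmann \cite{We} would let us separate the wings from each other or from $\Gamma$, and this leads to a contradiction. In the other boxes we extend the wings to $\Gamma$ with uniform Lipschitz bounds. The resulting map is not a retraction, but it is good enough.

We also need the uniqueness of blow-up limits of $E$ at every point, in a form that applies to long annuli. Uniqueness was known in many cases \cite{Ta,Da2,Da5}. We prove it with a two-sided logarithmic epiperimetric inequality. That tool comes from \cite{EnSV,EdSV}, the use of the \L ojasiewicz inequality goes back to \cite{Si}, and our competitor is related to those of \cite{Wh,Da2}. The induction on densities in Section~\ref{S8} is a bubbling argument of a familiar kind; compare \cite{Ed}.

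Section~\ref{S2} introduces $E$ and a topological way to produce competitors, and Section~\ref{S3} recalls the known regularity results. In Section~\ref{S4} we show that the wings cannot be separated. Section~\ref{S5} contains the uniqueness statement. The boxes are built in Section~\ref{S6}, defects are counted in Section~\ref{S7}, and the other boxes are filled in Section~\ref{S8}. The proof ends in Section~\ref{S9}, and Section~\ref{S10} gives variants. Condition \eqref{1a1} is used only in Section~\ref{S7}.

\section{Spanning sets and minimizing sequences}\label{S2}

A \emph{null} set is a set of vanishing $\H^2$ measure, and \emph{rectifiable} means $2$-rectifiable with finite measure. We often use Borsuk's homotopy extension theorem: if two maps from a closed subset of a metric space to an absolute neighborhood retract are homotopic, and one of them extends to the whole space, then so does the other.

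\begin{defi}
A compact set $F$ \emph{spans} if for every connected open set $U\supset F\cup\Gamma$ there is a continuous map $\varphi:E_0\to U$ such that
\begin{equation}\label{2a1}
\text{$\varphi_{|\Gamma_l}$ is freely homotopic to $\Gamma_l$ in $U$ whenever $\Gamma_l\subset E_0$.}
\end{equation}
\end{defi}

Any two maps from a proper closed subset of a circle to $U$ are homotopic. By homotopy extension and approximation, we can therefore take $\varphi$ Lipschitz and equal to the identity on $E_0\cap\Gamma$.

Suppose that $F$ spans and that $h$ is a continuous map from $F\cup\Gamma$ to a connected open set or CW complex $\Xi$. Then
\begin{equation}\label{2a2}
\text{there is $\varphi:E_0\to\Xi$ with $\varphi_{|\Gamma_l}$ homotopic to $h_{|\Gamma_l}$ whenever $\Gamma_l\subset E_0$.}
\end{equation}
Indeed $h$ extends to a polyhedral neighborhood, then over finitely many arcs that join its components, and then to a connected open set.

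Call a Lipschitz map $\psi:\R^n\to\R^n$ \emph{admissible for $F$} if it maps each $\Gamma_l$ that is contained in $F$ to itself, with degree one.

\begin{lem}\label{l2}
Suppose that $F$ spans and $\psi$ is admissible for $F$.

{\rm(i)} For every neighborhood $W$ of $F$, some competitor is contained in the union of $\psi(W)$ and a null set.

{\rm(ii)} If $F$ is rectifiable, then $m_0\le J(\psi(F))$.
\end{lem}

\begin{proof}
(i) We may assume that $W$ is compact and misses an arc of each $\Gamma_l\not\subset F$. Modify $\psi$ on this arc by inserting a loop which runs backwards along $\psi(\Gamma_l)$, goes to $\Gamma_l$ along a segment, turns once around $\Gamma_l$, and returns along the segment. Extend the result from $W\cup\Gamma$ to a Lipschitz map of $\R^n$, still called $\psi$. There is now a Lipschitz homotopy $h:\Gamma\times[0,1]\to\R^n$ from the identity to $\psi_{|\Gamma}$ whose image is null.

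Let $\pi$ be a Lipschitz retraction of a neighborhood of $\Gamma$ onto $\Gamma$, and put $d=\dist(\cdot,\Gamma)$. For $\delta$ small, let $q$ equal $\pi$ on $\{d\le2\delta\}$ and the identity on $\{d\ge3\delta\}$, with linear interpolation in between. Set $\Psi=\psi\circ q$ on $\{d\ge\delta\}$ and $\Psi=h(\pi,d/\delta)$ on $\{d\le\delta\}$. This Lipschitz map fixes $\Gamma$, and sends a small polyhedral neighborhood of $F\cup\Gamma$ into the union of $\psi(W)$ and a null set. The same holds after we add segments to make the polyhedron connected. Let $\pi'$ be a Lipschitz retraction of a connected open set $U$ onto that polyhedron, and take $\varphi:E_0\to U$ Lipschitz and equal to the identity on $E_0\cap\Gamma$. The linear homotopy from the identity to $\Psi\circ\pi'\circ\varphi$ is a sliding deformation.

(ii) Let $\eps>0$. It suffices to find a Lipschitz map $\psi'$ that sends each $\Gamma_l$ to itself with degree one, and a neighborhood $W$ of $F$ with $\H^2(\psi'(W)\sm F)\le C\eps$. We can then apply (i) to $\psi\circ\psi'$.

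Choose a finite union $M$ of disjoint closed $C^1$ disks, away from $\Gamma$, with $\H^2(F\triangle M)\le\eps$. There is a $C$-Lipschitz map $\psi_1$, equal to the identity on $M\cup\Gamma$, that sends into $M$ a thin open neighborhood $O$ of slightly smaller disks. We can arrange that $\H^2(F\sm O)\le2\eps$, so the compact set $K=\psi_1(F\sm O)$ has measure at most $C\eps$. Take an open set $V\supset K$ with $\H^2(M\cap V)\le C\eps$.

Let $\psi_2$ be a Federer--Fleming projection of $K\cup M$ inside $V$ \cite[Chapter 3]{DS}, for a fine biLipschitz grid in which $\Gamma$ is a union of edges (as in \cite[Section 10]{DL}). It satisfies $\H^2(\psi_2((K\cup M)\cap V))\le C\eps$. Since the centers of projection avoid the compact set being projected, it sends a whole neighborhood of $K$ into a finite union of $2$-faces. The measure of the image of that neighborhood tends to $\H^2(\psi_2(K))$ as the neighborhood shrinks. So $\psi'=\psi_2\circ\psi_1$ works.
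\end{proof}

A Federer--Fleming projection shows that $m_0<\infty$. By \cite[Corollary 4.1]{La} (see also \cite[Section 2]{DL}), there is a minimizing sequence $F_k$ such that $\H^2_{|F_k}$ converges weakly to $\H^2_{|E}$. Here $E$ is rectifiable, equal to the support of $\H^2_{|E}$, locally Ahlfors regular, and sliding almost minimal with gauge function $Cr^\alpha$. Also $J(E)\le m_0$, so $E$ is compact. It may be empty. \emph{This set $E$ is fixed from now on.}

\begin{lem}
The set $E$ spans.
\end{lem}

\begin{proof}
Given $U$, take a compact polyhedral neighborhood $N\subset U$ of $E\cup\Gamma$, and a large cube $Q_0$. The measure of $F_k$ tends to $0$ on every compact set that misses $E$. For $k$ large, a Federer--Fleming projection that fixes $\Gamma$ therefore sends $F_k$ into the union of $N$, finitely many edges, and the complement of $Q_0$. Keep $N$ fixed, send the complement of $Q_0$ to a point of $U$, and send the edges to paths in $U$. Composing with the deformation that defines $F_k$ gives \eqref{2a1}.
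\end{proof}

By Lemma~\ref{l2}(i), Theorem~\ref{t1} will follow once we find
\begin{equation}\label{2a3}
\text{a map $\psi$, admissible for $E$, that sends a neighborhood of $E$ into $E$.}
\end{equation}
Lemma~\ref{l2}(ii) gives
\begin{equation}\label{2a4}
J(E)\le J(F)\quad\text{for every rectifiable set $F$ that spans.}
\end{equation}

Say that $\Gamma_l$ is \emph{loose} if for each $\eps>0$ there is a rectifiable spanning set $F$ which does not contain $\Gamma_l$, coincides with $E$ near the other components, and satisfies $\H^2(F\sm E)\le\eps$. This is the case if $\Gamma_l\not\subset E$. Applying Lemma~\ref{l2}(ii) to these sets, we see that $E$ then minimizes $J$ in $\cE(E,\Gamma\sm\Gamma_l)$. Thus near a loose component $E$ is almost minimal with no boundary condition. Let $\Gamma'\subset E$ be the union of the components that are not loose.

\begin{lem}\label{lcomp}
Let $B$ be a small open ball. Let $F_B$ be a compact rectifiable set that contains $(E\cap\d B)\cup(\Gamma'\cap\overline B)$, and suppose that the inclusion of this set in $F_B$ is null-homotopic. Then $J(E\cap B)\le J(F_B)$.
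\end{lem}

\begin{proof}
A null-homotopic map into an open set extends over $\overline B$. So if $\overline B$ meets no loose component, $(E\sm B)\cup F_B$ spans by \eqref{2a2}, and \eqref{2a4} applies. If $\overline B$ meets a loose $\Gamma_l$, use the same argument with $(E,\Gamma\sm\Gamma_l)$ in place of $(E_0,\Gamma)$.
\end{proof}

\section{Blow-up limits and local retractions}\label{S3}

Two sets are \emph{$\eps$-close in $B(x,r)$} if the part of each one in the ball lies within $\eps r$ of the other.

A sequence of \emph{rescalings} is a sequence $E_k=(E-x_k)/r_k$, with $x_k\in E$ and $r_k\to0$, of one of two types. In the boundary type $x_k\in\Gamma'$, and the rescaled curves tend to a line $L$. In the interior type $\dist(x_k,\Gamma')/r_k\to\infty$, and we put $L=\emptyset$. We use three known facts.

\medskip\noindent{\bf (A) Limits} (\cite{Da1} and \cite[Part V and Sections 27--28]{Da4}). A subsequence of $E_k$ converges, locally in Hausdorff distance and as measures, to a sliding minimal set $S\supset L$ with boundary $L$, which is the support of $\H^2_{|S}$. For a suitable $C$, the function
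\[
\theta(x,r)=(\pi r^2)^{-1}\H^2(E\cap B(x,r))+Cr^\alpha
\]
is nondecreasing for small $r$, if $x\in\Gamma'$ or $r<\dist(x,\Gamma')$. (This also follows from Lemma~\ref{lcomp}, by comparison with a cone.) Its limit $\theta(x,0)$ is the density at $x$. The same monotonicity holds for $S$ with $C=0$, and if the ratio is constant then $S$ is a cone.

Let $\cX$ be the family of those limits $S$, with their boundary $L$, that are cones centered at $0$. By diagonal arguments $\cX$ is compact, and it contains the blow-ups and blow-downs of all the limits $S$.

\medskip\noindent{\bf (B) Cones} (\cite{Da1} and \cite[Proposition 2.1]{Da5}). The link $X\cap\d B(0,1)$ of $X\in\cX$ is a finite union of geodesic arcs. Away from the two \emph{poles} $L\cap\d B(0,1)$, its only singularities are triple points with angles $2\pi/3$. A pole is the end of one arc, or of two arcs with an angle in $[2\pi/3,\pi]$, or of three arcs with angles $2\pi/3$. In the last case we call it a \emph{triple pole}; the density of $X$ is then at least $3/2$.

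Call a cone \emph{simple} if it is a plane or a $\bY$ (interior type), or if it consists of one half plane, or of two half planes at an angle in $[2\pi/3,\pi]$, bounded by $L$ (boundary type).

\medskip\noindent{\bf (R) Regularity} (\cite{Ta,Da2} and \cite[Theorems 31.1, 32.1, 33.1, 34.1]{Da5}, in the form given in \cite[Section 5]{DL}). Suppose that $r$ is small and that $E$ is $\eps$-close in $B(x,r)$ to a simple cone centered at $x$. For the interior type assume that the ball misses $\Gamma'$. For the boundary type assume that $x\in\Gamma'$ and that $L$ is the tangent line. Then in $B(x,r/C)$ the set $E$ is a union of at most three Lipschitz graphs, arranged along a Lipschitz curve like the faces of the cone, with Lipschitz constants that tend to $0$ with $\eps$ and $r$. There is one exception. For two half planes at an angle near $2\pi/3$, the curve may leave $\Gamma$, and it is then joined to $\Gamma$ by a thin third face that makes angles $2\pi/3$ with the other two.

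\medskip
Say that a closed set $F$ is \emph{$\Lambda$-retractable in a ball $B$} if some $\Lambda$-Lipschitz map $B\to F$ fixes $F\cap B$. In (R), the set $E$ is locally biLipschitz to a plane, a half plane, or a $\bY$ with one face possibly cut along a Lipschitz graph. These are Lipschitz retracts of $\R^3$, so $E$ is $C$-retractable in $B(x,r/C)$. Its sections transverse to the axis are arcs or tripods.

The next lemma is a uniform version of \cite[Lemma 10.1]{DL}.

\begin{lem}\label{lglue}
Let $\tau\ge0$ be $1$-Lipschitz on $\R^n$, and let $F$ be $\Lambda$-retractable in $B(x,\tau(x))$ for each $x\in F$. There is a $C$-Lipschitz map $R:\R^n\to\R^n$ that fixes $F$ and sends $\{\dist(\cdot,F)\le c\tau\}$ into $F$. The constants depend only on $n$ and $\Lambda$.
\end{lem}

\begin{proof}
Cover $F\cap\{\tau>0\}$ by balls $B_i=B(x_i,\tau(x_i)/100)$, $x_i\in F$, such that the $\frac15B_i$ are disjoint. Split them into a bounded number of families, in each of which the $8B_i$ are disjoint. Cutting off the given retractions, we get for each family a $C$-Lipschitz map that fixes $F$ and sends its balls $4B_i$ into $F$. Let $R$ be the composition of these maps. Each partial composition moves a point $x$ by at most $C\dist(x,F)$. So if $0<\dist(x,F)\le c\tau(x)$, the image of $x$ lies in some $4B_i$ when the family of $B_i$ acts, and afterwards it stays in $F$.
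\end{proof}

\begin{lem}\label{lcone}
For each $\Lambda$ there are $\eps>0$ and $\Lambda'$ with the following property. Suppose that $F\ni0$ is $\eps$-close to a fixed cone $X$ in $B(0,r)$ for all $r\le a$, and is $\Lambda$-retractable in $B(x,|x|/\Lambda)$ for $x\in F\cap B(0,a)$. Then $F$ is $\Lambda'$-retractable in $B(0,a/4)$.
\end{lem}

\begin{proof}
Apply Lemma~\ref{lglue} with $\tau(x)=\Lambda^{-1}\min(|x|,a-|x|)_+$. For some $c>0$ and all small $\eps$, the map $R$ sends $\{|x|\le a/4,\ \dist(x,X)\le c|x|\}$ into $F$. Let $\chi$ be Lipschitz, equal to $1$ on $[0,c/2]$ and to $0$ on $[c,\infty)$, with $0\le\chi\le1$. The retraction is $x\mapsto R\big(\chi(\dist(x,X)/|x|)\,x\big)$.
\end{proof}

\section{Horns and their slices}\label{S4}

Write the points of $\R^n$ as $(t,y)\in\R\times\R^{n-1}$. Put $L=\{y=0\}$ and $x_t=(t,0)$. Given unit vectors $v_1,v_2,v_3\in\R^{n-1}$ with sum $0$, let
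\[
Y=\{(t,rv_j):t\in\R,\ r\ge0,\ j=1,2,3\},\qquad Q=\{a\le t\le1,\ |y|\le\kappa t\},
\]
where $0<a\le1/2$ and $0<\kappa\le10^{-4}$.

Consider coordinates $(t,y)$, on an open set of diameter at most $\eps$ that meets $\Gamma'$, in which $\Gamma$ is the line $L$. Assume that they are given by a dilation composed with a $1.001$-biLipschitz map, and that their range contains $Q$. We call $Q$ an \emph{$\eps$-horn} if there is a $1$-Lipschitz function $\sigma$, with $0\le\sigma(t)\le\kappa t/2$, for which the following holds.
\begin{itemize}
\item The set $E\cap Q$ is the union of the \emph{core} $K=E\cap Q\cap\{|y|\le\sigma(t)\}$ and three \emph{wings}. The wings make up $E\cap Q\cap\{|y|\ge\sigma(t)\}$, and have $10$-Lipschitz parameterizations
\[
w_j(t,r)=(t,r\omega_j(t,r)),\quad \sigma(t)\le r\le\kappa t,\qquad |\omega_j|=1,\quad|\omega_j-v_j|\le1/10.
\]
\item Define $p:E\cap Q\to Y\cap Q$ by $p(t,y)=x_t$ on $K$ and $p(w_j(t,r))=(t,\lambda v_j)$, where $\lambda=\kappa t(r-\sigma(t))/(\kappa t-\sigma(t))$. Then $|p-\id|\le\eps$. Moreover $\H^1(E\cap\d Q)\le\eps^{-1/2}$.
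\end{itemize}
Suppose that rescalings of $E$ tend to a cone with a triple pole, and let $\kappa$ be small. By (R), they contain $\eps_k$-horns around that pole, with $\eps_k\to0$; the two end slices are chosen with the coarea formula. The coordinate $t$ can be either the projection on the tangent line or the distance to the center.

The map $p$ is $C$-Lipschitz. So the segments $[x,p(x)]$, $x\in E\cap\d Q$, fill a set of measure at most $C\eps^{1/2}$ in our coordinates. Let $F_0$ be the union of this set, $Y\cap\d Q$, and $E\sm\operatorname{int}Q$. Let $u_j$ be the boundary loop of the $j$-th face of $Y\cap Q$, based at $x_a$, which runs first in $\d Q$ and returns along $L$. Let $u_0$ be the constant loop. We think of the index $0$ as standing for $\Gamma$.

\begin{lem}\label{lunzip}
Let $Q$ be an $\eps$-horn, with $\eps$ small enough depending on $\kappa$. Let $\sim$ be an equivalence relation on $\{0,1,2,3\}$ with at least two classes. There is a connected open set $U\supset F_0\cup\Gamma$ such that $u_j=u_k$ in $\pi_1(U)$ whenever $j\sim k$, and no map $E_0\to U$ satisfies \eqref{2a1}.
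\end{lem}

\begin{proof}
It suffices to find a compact set $F\supset F_0$ that does not span, and such that the required homotopies exist in $F\cup\Gamma$.

Suppose first that $1\sim2\sim3$. Add to $F_0$ a copy of $Y\cap Q$ whose spine has been pushed slightly in the direction $v_1$ over a short interval. The resulting set misses a point of $\Gamma'$, and differs from $E$ in a small ball and by a small measure. It does not span, because this component is not loose.

Otherwise one wing, say the third, is equivalent to neither of the other two. Let $m$ be the area of a face of $Y\cap Q$. If $3\not\sim0$, add to $F_0$ the faces $1$ and $2$. If $3\sim0$, add the face $3$, the flat trapezoid between the outer edges of faces $1$ and $2$, and the two triangles that close its ends. The added area is at most $2.8\,m$, since $1+\sqrt3<2.75$. The three wings have area at least $3m-C\eps$, and $f$ is almost constant on $Q$. So $J(F)<J(E)$, and $F$ does not span, by \eqref{2a4}.
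\end{proof}

\begin{lem}\label{lslice}
In such a horn, and for $a<t_0<1$, one component of $E\cap Q\cap\{t=t_0\}$ contains $x_{t_0}$ and the slices of all three wings.
\end{lem}

\begin{proof}
Otherwise the slice splits into two disjoint compact sets that separate these four pieces into two classes. This defines a relation $\sim$; let $U$ be given by Lemma~\ref{lunzip}. By compactness the splitting persists for $t$ in a short interval $I$ around $t_0$. Let $Y'$ be the complex obtained from $Y\cap Q$ by doubling the spine over the interior of $I$, with one copy for each class. We identify the copy for the class of $0$ with $I\times\{0\}\subset L$. Then $p$ lifts to a continuous map $E\cap Q\to Y'$.

The inclusion of $(Y\cap\d Q)\cup(L\cap Q)$ in $U$ extends to $Y'$. Indeed the faces in the class of $0$ have null-homotopic boundaries. The other faces have the same $u_j$, so we can map the second copy of $I$ to a path that makes their boundaries null-homotopic too.

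We obtain a map $E\cap Q\to U$ which is equal to $p$ on $(E\cap\d Q)\cup(L\cap Q)$. On that set $p$ is homotopic to the identity in $F_0\cup\Gamma$. By homotopy extension, there is a map $E\cup\Gamma\to U$ that is the identity on $\Gamma$ and outside $Q$. Since $E$ spans, \eqref{2a2} contradicts the choice of $U$.
\end{proof}

\section{Uniqueness of blow-up limits}\label{S5}

\begin{pro}\label{pneck}
{\rm(i)} Suppose that the rescalings $(E-x_k)/r_k$ tend to $X\in\cX$, that $0\le s_k<r_k$, and that $\theta(x_k,r_k)-\theta(x_k,s_k)\to0$. Then $(E-x_k)/t_k\to X$ whenever $t_k\le r_k$ and $s_k/t_k\to0$. In particular $E$ has a unique blow-up limit at each of its points.

{\rm(ii)} The densities of the cones of $\cX$ form a finite set.
\end{pro}

Put the center at the origin. In the boundary case we rotate the tangent line onto $L$. We then straighten $\Gamma$ by a map that preserves $|x|$ and is $(1+Cr^\alpha)$-biLipschitz on $B(0,r)$; it is obtained by moving each sphere slightly near its two poles. Let $\ell_0$ be the length of the link of $X$, and set
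\[
A(r)=2r^{-2}\H^2(E\cap B(0,r)),\qquad \ell(r)=r^{-1}\H^1(E\cap\d B(0,r)).
\]

\begin{lem}\label{lepi}
For $X\in\cX$ there are $\eps,c>0$ and $\beta\in[1,2)$ with the following property. Suppose that $r_0\le\eps$ and that $E$ is $\eps$-close to $X$ in $B(0,4r_0)$. In the interior case suppose also that $\dist(0,\Gamma')\ge r_0/\eps$. Then for almost every $r\in[r_0,2r_0]$,
\begin{equation}\label{5a1}
A(r)\le\ell(r)-c\min\big(|\ell(r)-\ell_0|^\beta,1\big)+Cr^\alpha.
\end{equation}
\end{lem}

\begin{proof}
We choose $\delta$ small, and then $\eps$ much smaller. By (A) we have $A(r)\le\ell_0+\delta/2$, so we may assume that $\ell=\ell(r)\le\ell_0+\delta$. Rescale to $r=1$ and put $Z=E\cap\d B(0,1)$. We construct a set $F_B$ for Lemma~\ref{lcomp}.

\smallskip\noindent\emph{Step 1: a graph inside $Z$.}
Subdivide the link of $X$ into arcs of length at most $1/100$, with the poles and the triple points among the vertices. Around each vertex take the closed cap of radius $\delta$. By (R), outside the caps $Z$ consists of one Lipschitz arc for each arc of the link. The \emph{terminals} of a cap $D$ are the ends of these arcs on $\d D$, together with the center if it is a pole. There are at most four of them. They lie in a single component $K_D$ of $Z\cap D$, by Lemma~\ref{lslice} at a triple pole and by (R) elsewhere.

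Let $T_D$ be a shortest continuum in $K_D$ that contains the terminals. It is a tree. If we allow edges of length zero, its leaves are the terminals and it has at most two other vertices. An arc of $T_D$ thus consists of at most three pieces of edges. A path in $K_D$ that joins the ends of this arc, and otherwise avoids $T_D$, can replace any one of these pieces, so it is at least as long as each of them. Hence the distance in $T_D$ is at most three times the intrinsic distance of $K_D$.

Maps into metric trees extend with the same Lipschitz constant. So there is a retraction $\pi_D:K_D\to T_D$ that is $3$-Lipschitz for the intrinsic distance. It is continuous, because on a continuum of finite length that distance induces the usual topology. The segments $[x,\pi_D(x)]$ fill a set of measure at most $C\delta\H^1(K_D\sm T_D)$.

Next write $K_D$ as a decreasing intersection of sets $O_i$ that are open and closed in $Z\cap D$, with $O_0=Z\cap D$. The length of $O_i\sm O_{i+1}$ tends to $0$. So these differences split into finitely many compact pieces whose diameters tend to $0$ as $i\to\infty$. For each piece, add the cone over it from one of its points, and a shortest segment from that point to $K_D$.

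Let $Z'\subset Z$ be the union of the trees $T_D$ and the outer arcs, and let $\ell'$ be its length. Together with $Z$, the sets we added form a compact rectifiable set of measure at most $C\delta(\ell-\ell')$. Inside it, $Z$ can be deformed into $Z'$ while $Z'$ stays fixed.

The set $Z'$ is parameterized by one of finitely many abstract graphs $\bG$, with some edges possibly collapsed. It remains to extend this parameterization to the cone over $\bG$, keeping the rays over the poles in $L$. Let $z$ list the positions of the vertices other than the poles, in analytic charts of the sphere. Let $\cL(z)$ be the sum, over the edges, of the spherical distances between their ends. Let $z_0$ be the configuration in which each vertex is at the center of its cap. Then $\cL(z_0)=\ell_0$ and $|z-z_0|\le C\delta$. In particular all the edges of $Z'$ have length at most $1/10$.

\smallskip\noindent\emph{Step 2: we straighten the edges.}
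Let $\gamma:[0,\lambda]\to\d B(0,1)$ parameterize an edge by arc length, and let $d$ be the distance between its ends. Write $\gamma=\gamma_0+h$, where $\gamma_0''+\gamma_0=0$ and $h$ vanishes at both ends. The quadratic form $\int|\gamma'|^2-|\gamma|^2$ vanishes on $\gamma$, and $\gamma_0$ and $h$ are orthogonal for it. Computing it on $\gamma_0$ gives
\[
\int|h'|^2\ \ge\ \int|h'|^2-|h|^2\ =\ \frac{2(\cos d-\cos\lambda)}{\sin\lambda}\ \ge\ \lambda-d.
\]
On the planar sector with polar coordinates $(\rho,s)\in[0,1]\times[0,\lambda]$, consider $u=\rho\gamma_0(s)+\rho\chi(\rho)h(s)$ with $\chi(1)=1$. For $\chi=1$, its energy $\frac12\int|\nabla u|^2$ is $\lambda/2$. The map $\rho\gamma_0$ is linear, so the cross term in the energy does not depend on $\chi$. The energy of $\rho\chi h$ is at least $\frac14\int|h'|^2$ for $\chi=1$. For $\chi=(2\rho-1)_+$ it is at most $\frac18\int|h'|^2$, because $\int|h|^2\le(\lambda/\pi)^2\int|h'|^2$.

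With the second choice, $u$ therefore has area at most $\lambda/2-(\lambda-d)/8$. The rays over the vertices remain straight. Since $|\gamma_0|\ge1$, the region $\{\rho|\gamma_0|\le1/2\}$ parameterizes the flat sector of radius $1/2$ over the geodesic between the ends of $\gamma$. These flat sectors have total area $\cL(z)/8$, and we now replace them.

\smallskip\noindent\emph{Step 3: we move the vertices.}
Near $z_0$, the function $\cL$ is Lipschitz, semiconvex and subanalytic. The \L ojasiewicz inequality for nonsmooth subanalytic functions \cite[Theorem 3.1]{BDL} gives $\beta\in[1,2)$ such that
\[
|\cL(z')-\ell_0|^{\beta/2}\le C|\xi|\quad\text{for $z'$ near $z_0$ and every subgradient $\xi$ of $\cL$ at $z'$.}
\]
(If $z_0$ is not critical, $|\xi|$ is simply bounded below.) Take $M$ large, and let $z'$ minimize $\cL+M|\cdot-z|^2$ in a fixed neighborhood of $z_0$. Then $|z-z'|\le C/M$, the vector $2M(z-z')$ is a subgradient at $z'$, and $g:=\cL(z)-\cL(z')\ge M|z-z'|^2$. It follows that $|\cL(z)-\ell_0|^\beta\le C_Mg$.

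Let $z(\rho)=z'$ for $\rho\le1/4$, and let $z(\rho)$ move linearly from $z'$ to $z$ on $[1/4,1/2]$. On the sphere of radius $\rho\le1/2$, draw the geodesic graph with vertices $z(\rho)$. By semiconvexity, the surface swept out has area at most
\[
\int_0^{1/2}\rho\,\cL(z(\rho))\,(1+C|z-z'|^2)\,d\rho\ \le\ \frac{\cL(z)}8-\frac g{32}+C|z-z'|^2\ \le\ \frac{\cL(z)}8-\frac g{64}.
\]

The three steps give a set $F_B$ with
\[
\H^2(F_B)\le C\delta(\ell-\ell')+\frac{\ell'}2-\frac{\ell'-\cL(z)}8-\frac g{64}\le\frac\ell2-c(\ell-\cL(z))-c|\cL(z)-\ell_0|^\beta.
\]
Now \eqref{5a1} follows from Lemma~\ref{lcomp}. The term $Cr^\alpha$ accounts for $f$ and for the straightening of $\Gamma$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pneck}]
Let $x^\perp$ be the component of $x$ normal to $E$. By the coarea formula,
\[
A(r)-A(s)\ge2\int_s^r(\ell-A)\frac{d\rho}\rho+\int_{E\cap\{s\le|x|<r\}}\frac{|x^\perp|^2}{|x|^4}\,d\H^2 .
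\]
Put $e(r)=A(r)-\ell_0+C_1r^\alpha$, with $C_1$ large. Use \eqref{5a1} and $|A-\ell_0|\le|\ell-\ell_0|+|\ell-A|$. On any interval of radii where Lemma~\ref{lepi} applies, we get
\begin{equation}\label{5a2}
e(r)-e(s)\ge c\int_s^r|e|^\beta\frac{d\rho}\rho+\int_{E\cap\{s\le|x|<r\}}\frac{|x^\perp|^2}{|x|^4}\,d\H^2.
\end{equation}
If $X'\in\cX$ is close to $X$, apply \eqref{5a2} to rescalings that tend to $X'$. The left side tends to $0$, so the link of $X'$ has length $\ell_0$. Thus the density is locally constant on the compact set $\cX$, which proves (ii).

Let $\Delta_i$ be the increment of $e$ on the $i$-th of a sequence of consecutive dyadic intervals, and let $m_i\le1$ be the maximum of $|e|$ there. Either $\Delta_i\ge m_i/2$, or $|e|\ge m_i/2$ on the whole interval. In both cases $\Delta_i\ge cm_i^\beta$. Hence $\Delta_i^{1/2}$ is at most $C$ times the integral of $|s|^{-\beta/2}$ between the two extreme values of $e$ on the interval. Summing,
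\begin{equation}\label{5a3}
\sum_i\Delta_i^{1/2}\le C\sup|e|^{1-\beta/2}.
\end{equation}

Fix a smooth bump $b\ge0$ supported in $(1,2)$. For $\phi$ smooth on the unit sphere, set
\[
\mu_r(\phi)=\int_E\phi(x/|x|)\,b(|x|/r)\,|x|^{-2}\,d\H^2 .
\]
Let $\zeta$ be the function supported in $(r/2,2r)$ with $\rho\zeta'(\rho)=b(2\rho/r)-b(\rho/r)$. The field $V=\phi(x/|x|)\zeta(|x|)x/|x|^2$ is tangent to $L$. Almost minimality, tested on $\id\pm r^{2+\alpha/2}V$, gives $|\int_E\operatorname{div}_EV|\le C_\phi r^{\alpha/2}$. Since $\operatorname{div}_EV=\phi\,\zeta'(|x|)/|x|+O(|x^\perp|/r^3)$, we deduce from \eqref{5a2} that
\begin{equation}\label{5a4}
|\mu_r(\phi)-\mu_{r/2}(\phi)|\le C_\phi\big((e(2r)-e(r/2))^{1/2}+r^{\alpha/2}\big).
\end{equation}

Suppose that (i) fails. Then for some small $\eps$, and along a subsequence, there is a first radius $t_k=2^{-i_k}r_k$ at which $E-x_k$ is not $\eps$-close to $X$, and $s_k/t_k\to0$. By the assumption on $\theta$, a subsequence of $(E-x_k)/t_k$ tends to a cone $X'$, and $X'\ne X$. Lemma~\ref{lepi} applies between $t_k$ and $r_k$, where $\sup|e|\to0$. By \eqref{5a3} and \eqref{5a4}, the links of $X$ and $X'$ carry the same length measure. So $X'=X$, a contradiction.
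\end{proof}

Fix $\delta_0>0$ smaller than half the gap between any two of the densities in (ii). Let $\cX_0\subset\cX$ consist of the cones of interior type and the cones of boundary type with density less than $3/2$. This family is compact and has no triple poles. By (B), (R) and compactness, there is a constant $\Lambda_0$ with the following property. If $E$ is close enough in a small ball $B(x,2r)$ to $x+X$, where $X\in\cX_0$ has the type of the ball, then $E$ is $\Lambda_0$-retractable in $B(z,r/\Lambda_0)$ for all $z\in E\cap\d B(x,r)$.

Let $\Lambda\ge\Lambda_0$ be the constant that Lemma~\ref{lcone} associates to $\Lambda_0$. For $z\in\R^n$ put
\[
\tau(z)=\sup\{r\le1:\ E\text{ is $\Lambda$-retractable in }B(z,r)\}.
\]
This function is $1$-Lipschitz. Lemma~\ref{lglue} gives a Lipschitz map
\begin{equation}\label{5a5}
R:\R^n\to\R^n,\quad R=\id\text{ on }E,\quad R(\Omega)\subset E,\quad\text{where }\Omega=\{\dist(\cdot,E)\le c\tau\}.
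\end{equation}
By Proposition~\ref{pneck} and Lemma~\ref{lcone}, $\tau>0$ on $E\sm\Gamma'$.

\section{A description of $E$ near a triple pole}\label{S6}

In Sections \ref{S6}--\ref{S8} we assume that $0\in\Gamma'$, and that the blow-up limit of $E$ at $0$ has a triple pole $e_1=(1,0)$. We straighten $\Gamma$ by a $C^1$ diffeomorphism whose differential at $0$ is the identity. This does not change the limits of rescalings whose centers tend to $0$. Choose $\kappa\le10^{-4}$ so that the blow-up limit coincides with a set $Y$ as above on $\{|y|\le10\kappa t\}$. All our statements concern small $t>0$.

Put $\rho(t)=\inf\{r:\theta(x_t,r)\ge3/2-\delta_0\}$, so that $\rho(t)=o(t)$. We claim that for each $\eps>0$ there is a constant $A_\eps$ such that, for $t$ small enough,
\begin{equation}\label{6a1}
E\text{ is $\eps$-close to $Y$ in $B(x_t,r)$ whenever }A_\eps\rho(t)\le r\le5\kappa t.
\end{equation}
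Indeed, let $t_k\to0$. By the uniqueness of the blow-up limit at $0$, the conclusion holds for $r\ge R_k$, for some $R_k=o(t_k)$ such that $(E-x_{t_k})/R_k\to Y$. If $\rho(t_k)>0$, any limit of $(E-x_{t_k})/\rho(t_k)$ has a density at infinity in $[3/2-\delta_0,3/2]$, and hence equal to $3/2$. If $\rho(t_k)=0$, the density at $x_{t_k}$ is $3/2$ for the same reason. So $\theta(x_{t_k},s_k)\to3/2$ whenever $s_k\le R_k$ and $\rho(t_k)/s_k\to0$. Proposition~\ref{pneck} now gives \eqref{6a1}.

Fix a small $\eps$, write $A_0=A_\eps$, and set
\[
\sigma(t)=\inf_s\big(A_0\rho(s)+|t-s|\big).
\]
This function is $1$-Lipschitz. By \eqref{6a1} at a nearly optimal $s$, the set $E$ is $2\eps$-close to $Y$ in $B(x_t,2r)$ for $\sigma(t)\le r\le\kappa t$. Hence
\begin{equation}\label{6a2}
\rho\le\sigma\le A_0\rho .
\end{equation}
By (R), the part of $E\sm L$ in $\{\sigma(t)/2\le|y|\le\kappa t\}$ consists of three graphs of small slope over the faces of $Y$. We thus have wings $w_j(t,r)$, $\sigma(t)\le r\le\kappa t$, and a core $K$, with slices $K_t$. For $t_1$ small and $t_0\le t_1/2$, both chosen with the coarea formula, the region $\{t_0\le t\le t_1,\ |y|\le\kappa t\}$ is a horn to which Lemmas~\ref{lunzip} and \ref{lslice} apply.

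Let $\cS$ be the compact family of all limits $(S,\sigma_S)$ of
\[
\frac{E-x_{t_k}}{\sigma(t_k)}\quad\text{and}\quad\frac{\sigma(t_k+\sigma(t_k)\,\cdot\,)}{\sigma(t_k)},\qquad t_k\to0,\quad\sigma(t_k)>0 .
\]
By \eqref{6a1} and \eqref{6a2}, $S/r\to Y$ as $r\to\infty$, and consequently $\sigma_S(t)=o(|t|)$. Also $S\ne Y$, because $\theta(x_t,\sigma(t)/2A_0)<3/2-\delta_0$. By monotonicity,
\begin{equation}\label{6a3}
\text{the density of $S$ is less than $3/2$ at every point of $L$.}
\end{equation}
It is then at most $3/2-2\delta_0$, so \eqref{6a2} gives $\sigma_S>0$ everywhere. Therefore $\cS$ is invariant under \emph{recentering}, which replaces $S$ by $(S-x_t)/\sigma_S(t)$.

\begin{lem}\label{lliouville}
If $(S,\sigma_S)\in\cS$ and $\sigma_S\le1$, then $S$ is a translate of $Y$.
\end{lem}

\begin{proof}
For $r\ge2$, the wings of $S$ are minimal graphs $y=rv_j+h_j(t,r)$ of small slope, with $h_j\perp v_j$. By \eqref{6a1}, $h_j=o(r)$ uniformly in $t$. Each component of $h_j$ solves the uniformly elliptic equation $g^{ab}\d_{ab}h=0$, where $g$ is the induced metric. The maximum principle for bounded solutions on the strip $2\le r\le T$ gives $|h_j|\le C+o(T)r/T$. So $h_j$ is bounded, and interior estimates give $|\nabla h_j|\le C/r$.

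Let $y_j=y_j(t,T)$ be the point of the $j$-th wing, in the slice $S_t$, where $|y|=T$. By Lemma~\ref{lslice} and a passage to the limit, a continuum in $S_t\cap\{|y|\le T\}$ joins these three points. When its length is finite it contains a tripod, with some center $b$. The length of that tripod is at least $\sum v_j\cdot(y_j-b)=\sum v_j\cdot y_j$. Thus
\[
D(t,T):=\H^1(S_t\cap\{|y|\le T\})-\sum_jv_j\cdot y_j\ \ge0,
\]
and $D$ is nondecreasing in $T$.

Let $\top$ and $\perp$ denote the components tangent and normal to $S$. Put $\nu=|e_1^\perp|$, and view $y$ as a vector field on $\R^n$. Then $\operatorname{div}_Sy=1+\nu^2$ and $|y^\perp|\le C$. The field $y$ vanishes on $L$, so the first variation formula gives, for $\chi=\chi(t)\ge0$ with compact support,
\[
\int_{S\cap\{|y|<T\}}\chi\,(1+\nu^2)=\int_{S\cap\{|y|=T\}}\chi\,|y^\top|\,d\H^1+\int_{S\cap\{|y|<T\}}\chi'\;y^\perp\cdot e_1^\perp .
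\]
On a wing $y^\perp=(h_j-r\d_rh_j)^\perp$, so $|y^\top|^2=r^2+|h_j|^2-|y^\perp|^2\le r^2+Cr|\nabla h_j|$. Along $\{|y|=T\}$ this yields $|y^\top|\,d\H^1\le(v_j\cdot y_j+C|\nabla h_j|)\,dt$. By the coarea formula,
\begin{equation}\label{6a4}
\int_{S\cap\{|y|<T\}}\chi\nu^2+\int\chi D(t,T)\,dt\le C\sum_j\int\chi\,|\nabla h_j|\,dt+C\int_{S\cap\{|y|<T\}}|\chi'|\,\nu ,
\end{equation}
where $\nabla h_j$ is evaluated at the point $y_j(t,T)$.

Take $\chi=\zeta(t/T)^2$, with $\zeta=1$ on $[-1,1]$ and $\zeta=0$ outside $[-2,2]$. The first term on the right is bounded. The second is at most $\frac12\int\chi\nu^2+C$. Hence $\int_S\nu^2<\infty$, and by Cauchy--Schwarz the second term then tends to $0$ as $T\to\infty$.

So does the first. Indeed any limit of the functions $h_j(T\cdot,T\cdot)$, in $C^1_{\rm loc}$ of the open half plane, is bounded and harmonic. It does not depend on $t$, because $|\d_th_j|\le C\nu$. So it is constant.

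Thus $\nu=0$ and $D=0$ almost everywhere. The first equality, and stationarity for fields parallel to $e_1$, show that $S$ is invariant under translations along $L$. The second shows that its slice is a tripod with legs in the directions $v_j$.
\end{proof}

Suppose that the rescalings at $t_k$ tend to a translate of $Y$ that belongs to $\cS$. This translate contains $L$ and differs from $Y$. So $L$ lies inside one of its faces, at a distance from the spine that is bounded below, by the compactness of $\cS$. Therefore (R) applies at all its points.

Consequently there is $c_1>0$ such that, for any $M$ and for $k$ large, $t=t_k$ is \emph{$M$-clean} in the following sense:
\begin{itemize}
\item $\sigma(t)>0$, and $K_t$ is a tripod of length at most $10\sigma(t)$ that ends on the three wings;
\item $\tau\ge c_1\sigma(t)$ on $K_t$;
\item $E$ is retractable, with some constant, in $B(x_t,M\sigma(t))$.
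\end{itemize}
For the last property, map the ball into a thin neighborhood of the translate of $Y$ while fixing a thinner one, and then apply $R$.

\begin{lem}\label{lclean}
For each $M$ there is $C_M$ such that, if $t$ is small and $\sigma(t)>0$, each of the two intervals $t\pm[\sigma(t),C_M\sigma(t)]$ contains an $M$-clean point.
\end{lem}

\begin{proof}
Let $\cS'\subset\cS$ consist of the limits along sequences $t_k$ such that the distance from $t_k$ to the $M$-clean points, divided by $\sigma(t_k)$, tends to infinity. This family is closed and invariant under recentering. If the lemma fails then $\cS'$ is not empty: take a limit $S$ of counterexamples, recenter it far away on the side without clean points, and use $\sigma_S(t)=o(|t|)$.

Take $S\in\cS'$, and let $t_\eta$ maximize $\sigma_S(t)-\eta|t|$. Then $\sigma_S(t)\le\sigma_S(t_\eta)+\eta|t-t_\eta|$. Recentering at $t_\eta$ and letting $\eta\to0$, we get an element of $\cS'$ with $\sigma_S\le1$. By Lemma~\ref{lliouville} it is a translate of $Y$. The points $t_k$ that define it are then $M$-clean for $k$ large, a contradiction.
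\end{proof}

Take $M=1$. Since $\cS$ is compact and $\sigma_S>0$, the function $\sigma$ stays comparable to $\sigma(t)$ within distance $C_1\sigma(t)$ of $t$. By Lemma~\ref{lclean}, we can cut each component of $\{\sigma>0\}$ near $0$ into closed intervals $I=[t',t'']$ with clean endpoints, on which $\sigma$ is comparable to $|I|$. We call them \emph{boxes}, and put $K_I=\bigcup_{t\in I}K_t$.

For $j=1,2,3$, define a loop $\gamma_I^j$ in $K_I$ as follows. It goes from $x_{t'}$ to the $j$-th wing inside $K_{t'}$, follows the edge $w_j(t,\sigma(t))$, goes to $x_{t''}$ inside $K_{t''}$, and returns along $L$. Its length is at most $C|I|$.

\begin{defi}
A box $I$ is a \emph{defect} if one of the loops $\gamma_I^j$ fails to be null-homotopic in some neighborhood of $K_I$.
\end{defi}

\section{Defects do not accumulate}\label{S7}

\begin{pro}\label{pdefect}
If $E_0$ satisfies \eqref{1a1}, no box close enough to $0$ is a defect.
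\end{pro}

We use Sela's acylindrical accessibility \cite{Se}, with the bound in terms of the rank due to Weidmann \cite{We}. The following weak form is enough. \emph{Let a noncyclic, freely indecomposable group with $m$ generators act minimally and without inversions on a tree. If only the identity fixes a path of three edges, then there are at most $10m$ orbits of vertices.}

\begin{lem}\label{lgroup}
Let $A,G_1,\dots,G_N$ be groups and $\cJ$ a finite nonempty set. For $j\in\cJ$, let $u_j\in A$ and $g_i^j\in G_i$. Assume that for each $i$ the elements $g_i^j$, $j\in\cJ$, are distinct and different from $1$. Put
\[
G=\big\langle A*G_1*\dots*G_N\ \big|\ u_j=g_1^jg_2^j\cdots g_N^j,\ j\in\cJ\big\rangle .
\]
Let $H\subset G$ be a subgroup with $m$ generators that contains conjugates $h_1,\dots,h_q$ of elements $a_1,\dots,a_q\in A$. If $N\ge10(m+2q)+5$, there is a homomorphism $H\to A$ that sends each $h_l$ to a conjugate of $a_l$.
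\end{lem}

\begin{proof}
\emph{A splitting of $G$.} For $i\ne i'$, the elements $g_i^jg_{i'}^j$, $j\in\cJ$, freely generate a free subgroup of $G_i*G_{i'}$. Indeed, in a reduced word in these elements each letter merges with at most one neighbor, and the resulting syllable $g_{i'}^j(g_{i'}^k)^{-1}$ or $(g_i^j)^{-1}g_i^k$, $j\ne k$, is not trivial.

For $3\le i\le N-1$, let $\bF_i$ be the free group with basis $(e_i^j)_{j\in\cJ}$. Put
\[
V_2=A*G_1*G_2,\qquad V_i=G_i*\bF_{i+1}\ \ (3\le i\le N-2),\qquad V_{N-1}=G_{N-1}*G_N .
\]
Map $\bF_i$ to $V_{i-1}$ and to $V_i$ by the obvious inclusions and the formulas
\[
e_3^j=(g_1^jg_2^j)^{-1}u_j,\qquad e_i^j=g_i^je_{i+1}^j,\qquad e_{N-1}^j=g_{N-1}^jg_N^j .
\]
These maps are injective. At the two ends this follows from the previous paragraph (after killing $A$, for the first one). In the middle it holds because $V_i=G_i*\bF_i$. Thus
\[
G=V_2*_{\bF_3}V_3*_{\bF_4}\cdots*_{\bF_{N-1}}V_{N-1}.
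\]
Let $T$ be the Bass--Serre tree of this splitting.

For $3\le i\le N-2$, both $\bF_i$ and $\bF_{i+1}$ are free factors of $V_i$, so each meets its other conjugates trivially. A nontrivial cyclically reduced word in the $g_i^je_{i+1}^j$ keeps a syllable from $G_i$ after cyclic reduction, by the argument above. So it is not conjugate into $\bF_{i+1}$. Hence two distinct edges of $T$ at a vertex of type $V_i$ have stabilizers with trivial intersection. Every path of three edges passes through such a vertex, so only the identity fixes it.

\emph{The homomorphism.} We may replace $A$ by $A\times\Z^2$, since we can project back to $A$ at the end. Write $h_l=c_la_lc_l^{-1}$, and enlarge the image of $H$ by the groups $P_l=c_l(\langle a_l\rangle\times\Z^2)c_l^{-1}$. The new group $H$ has $m+2q$ generators. By Grushko's theorem it is a free product of freely indecomposable groups, each with at most $m+2q$ generators. By Kurosh's theorem each $P_l$ is conjugate in $H$ into one of the factors. Changing $c_l$, we may assume that it lies in that factor.

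Let $H'$ be a factor that contains some $P_l$. The edge stabilizers are free, so $P_l$ fixes exactly one vertex of $T$, namely $c_lV_2$. This vertex lies in every $P_l$-invariant subtree, and in particular in the minimal subtree $T'$ of $H'$. By accessibility, $T'$ has at most $10(m+2q)$ orbits of vertices. It therefore has no vertex of type $V_{N-1}$.

After a conjugation, $T'$ lies in the Bass--Serre tree of the subgroup
\[
O=V_2*_{\bF_3}\cdots*_{\bF_{N-2}}V_{N-2}=A*G_1*\dots*G_{N-2}.
\]
Then $H'\subset O$, and $c_l\in O$ for every $l$ such that $P_l\subset H'$. On $H'$ we use the retraction $O\to A$, which sends these $h_l$ to conjugates of $a_l$. On the factors that contain no $P_l$ we use the trivial homomorphism.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pdefect}]
Suppose that defects accumulate at $0$. For each defect $I$, choose a connected compact polyhedron $N_I\supset K_I$ in which one of the loops is essential. Let $g_I^j\in\pi_1(N_I)$ be the class of $\gamma_I^j$, and put $g_I^0=1$. Equality of these four elements defines a relation on $\{0,1,2,3\}$ with at least two classes. One such relation $\sim$ occurs arbitrarily close to $0$.

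Let $m$ bound the number of generators in \eqref{1a1}, let $q$ be the number of components of $\Gamma$, and put $N=10(m+2q)+5$. Take a horn $Q$, small enough for Lemma~\ref{lunzip}, that contains disjoint defects $I_1<\dots<I_N$ with the relation $\sim$. Let $U$ be given by that lemma, and put $A=\pi_1(U)$.

Attach to $U$ a separate copy of each $N_{I_i}$ along the segment $I_i\times\{0\}$. We map the core to this space. Outside the $I_i$, send $K_t$ to $x_t$. On $K_{I_i}$ use a map into $N_{I_i}$ which is constant on each of the two end slices, and is homotopic to the inclusion relative to the segment. Such a map exists by homotopy extension, because the end slices are trees.

Next attach a copy of each wing, by this map on its inner edge and by $p$ on its other three edges. We get a connected absolute neighborhood retract $\Xi$, and a map $E\cap Q\to\Xi$ equal to $p$ on $(E\cap\d Q)\cup(L\cap Q)$. As in Lemma~\ref{lslice}, this yields a map $h:E\cup\Gamma\to\Xi$ that is the inclusion on $\Gamma$.

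By van Kampen's theorem, $\pi_1(\Xi)$ is the free product of $A$ and the groups $\pi_1(N_{I_i})$, divided by the three relations $u_j=g_{I_1}^j\cdots g_{I_N}^j$. Equivalent indices give the same relation, and indices equivalent to $0$ give a trivial one. So $\pi_1(\Xi)$ is the group $G$ of Lemma~\ref{lgroup}, where $\cJ$ is the set of classes that do not contain $0$.

Replace $\Xi$ by a homotopy equivalent CW complex. Since $E\cup\Gamma$ has topological dimension at most $2$, the map $h$ is homotopic to a map into the $2$-skeleton $\Xi^2$. By \eqref{2a2}, there is a map $\varphi:E_0\to\Xi^2$ that sends each $\Gamma_l\subset E_0$ to a loop conjugate to the class $a_l\in A$ of $\Gamma_l$.

Let $P$ be a component of $E_0$, and $H=\varphi_*\pi_1(P)\subset G$. As $P$ is connected and locally path connected, $\varphi_{|P}$ lifts to the covering of $\Xi^2$ with fundamental group $H$. That covering is a $2$-complex, so the homomorphism $H\to A$ of Lemma~\ref{lgroup} is induced by a continuous map from it to $U$. Composing on each of the finitely many components $P$, we get a map $E_0\to U$ that satisfies \eqref{2a1}. This contradicts the choice of $U$.
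\end{proof}

\section{Lipschitz fillings in the other boxes}\label{S8}

\begin{pro}\label{pfill}
There is a constant $C$ such that, if $I$ is a box close enough to $0$ and is not a defect, then each loop $\gamma_I^j$, run at constant speed on the unit circle, extends to a $C|I|$-Lipschitz map from the unit disk to $E$.
\end{pro}

The difficulty is that $K_I$ may have topology at scales much smaller than $|I|$. We shall magnify those scales by homeomorphisms.

Let $E_k\to S$ be rescalings whose centers tend to $0$, and assume that $S$ satisfies \eqref{6a3}; this is no condition if $L=\emptyset$. Let $\tau_k$ and $\Omega_k$ be the rescaled versions of $\tau$ and $\Omega$. Call $x\in S$ a \emph{bubble point} if $\liminf\tau_k(x)=0$. By (R), a point where $S$ has a simple tangent cone is not a bubble point. All the tangent cones of $S$ lie in $\cX_0$, so the bubble points form a closed discrete set.

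\begin{lem}\label{lbubble}
Let $B$ be a closed ball, and $O$ a neighborhood of the bubble points in $B$. Along a subsequence, there are $\eta>0$ and uniformly Lipschitz homeomorphisms $H_k$ of $\R^n$ with the following properties. They preserve $L$, they are the identity outside $O$, and $H_k$ maps the $\eta$-neighborhood of $H_k^{-1}(E_k\cap B)$ into $\Omega_k$.
\end{lem}

\begin{proof}
Away from the bubble points, $\tau_k$ is bounded below and the identity will do. So it suffices to construct $H_k$ in an arbitrarily small ball $B(x,a)$ around one bubble point $x$. We argue by induction on the density $\theta_0$ of $S$ at $x$, which takes finitely many values, for all sequences at once. We treat all the cases where $x\notin L$ first, and then those where $x\in L$. In the second situation, all the centers $z$ below are taken on $L$.

The point $x$ is isolated among the centers $z\in S$ of density at least $\theta_0-\delta_0$. Otherwise a tangent cone at $x$ would have density $\theta_0$ at a second point. It would then be invariant under translations along a line, and hence simple.

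Fix a closed ball around $x$ that contains no other such center. Let $\theta_k$ be the rescaled version of $\theta$. Let $s_k$ be the infimum of the radii $s$ such that $\theta_k(z,s)\ge\theta_0-\delta_0$ for some center $z\in E_k$ in this ball. Choose a center $z_k$ with $\theta_k(z_k,2s_k)\ge\theta_0-\delta_0$. Then $s_k\to0$ and $z_k\to x$.

As in the proof of \eqref{6a1}, the choice of $\delta_0$ forces $\theta_k(z_k,r_k)\to\theta_0$ whenever $r_k\to0$ and $s_k/r_k\to0$. By Proposition~\ref{pneck}, along a subsequence all these scales give the same cone $X\in\cX_0$. So for any $\eps>0$, if $a$ is small and $M$ is large, then for $k$ large
\begin{equation}\label{8a1}
E_k\text{ is $\eps$-close to $z_k+X$ in $B(z_k,r)$ for }Ms_k/10\le r\le10a .
\end{equation}
If $s_k=0$ along a subsequence, Lemma~\ref{lcone} bounds $\tau_k(x)$ from below and we take $H_k=\id$.

Otherwise we may assume that $E_k'=(E_k-z_k)/s_k$ tends to a set $S'$. By the definition of $s_k$, the density of $S'$ is less than $\theta_0$ at every center. The induction hypothesis therefore applies to all its bubble points. By \eqref{8a1} they lie in $B(0,M/2)$. We get homeomorphisms $H_k'$ for $E_k'$ and the ball $\overline B(0,M)$, equal to the identity outside $B(0,M/2)$.

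Define
\[
H_k(z_k+\xi)=z_k+s_kH_k'(4M\xi/a)\quad\text{for }|\xi|\le a/4,
\]
and $H_k=\id$ for $|\xi|\ge a/2$. In between, let $H_k$ preserve each ray from $z_k$ and map the radii $[a/4,a/2]$ affinely onto $[Ms_k,a/2]$. These homeomorphisms are uniformly Lipschitz and preserve $L$.

For $|\xi|\le a/5$, the required inclusion is the one for $H_k'$. For $a/6\le|\xi|\le2a$, the map $H_k$ preserves directions from $z_k$. By \eqref{8a1}, a point of this region within $\eta$ of $H_k^{-1}(E_k)$ is therefore sent to a point $z$ with
\[
\dist(z,E_k)\le C(\eps+\eta/a)|z-z_k|\quad\text{and}\quad\tau_k(z)\ge|z-z_k|/C,
\]
where $C$ depends only on $\Lambda_0$. So $z\in\Omega_k$ if $\eps$ and $\eta$ are small.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pfill}]
Otherwise there are boxes $I_k$ tending to $0$, none of them a defect, for which the best constant tends to infinity. Rescale at an endpoint of $I_k$, so that $E_k\to S\in\cS$. The rescaled sets $K_k$ of $K_{I_k}$ lie in a fixed ball $B$, and the rescaled loops $\gamma_k$ have bounded length.

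Except for the interior of its segment in $L$, the loop $\gamma_k$ runs in clean slices and in a wing, where $\tau_k\ge c$. Apply Lemma~\ref{lbubble} with $O$ so small that it misses this part. Then $H_k\circ\gamma_k$ and $H_k^{-1}\circ\gamma_k$ differ from $\gamma_k$ only by a reparameterization of the segment. Since $I_k$ is not a defect, $\gamma_k$ is null-homotopic in every neighborhood of $H_k^{-1}(K_k)$.

Take a grid of cubes of diameter $\eta/4$, and let $P_k$ be the union of the closed cubes that meet $H_k^{-1}(K_k)$. In $P_k$, the loop $\gamma_k$ is null-homotopic, and a uniformly Lipschitz homotopy takes it to an edge loop of bounded length. There are only finitely many possibilities for $P_k$ and this edge loop. So $\gamma_k$ bounds a uniformly Lipschitz disk in $P_k$.

Apply $H_k$, and then the rescaled retraction \eqref{5a5}. We get a uniformly Lipschitz disk in $E_k$ bounded by $H_k\circ\gamma_k$. A linear homotopy inside $L\subset E_k$ changes its boundary to $\gamma_k$. This contradicts the choice of $I_k$.
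\end{proof}

\section{We assemble the deformation}\label{S9}

\begin{lem}\label{llocal}
For each $x_0\in\Gamma'$ there is a Lipschitz map $\Phi:\R^n\to\R^n$ that fixes $E\cap\Gamma$, maps $E$ into $E$, and maps a neighborhood of $x_0$ into $E$.
\end{lem}

\begin{proof}
Take $x_0=0$, and let $X$ be the blow-up limit there. If $X$ has no triple pole, (R) and Lemma~\ref{lcone} give a retraction near $0$, and we cut it off. Otherwise we do the following at each triple pole. By Proposition~\ref{pdefect}, we can work in a neighborhood of $0$ that contains no defect.

Let $E^\flat$ be obtained from $E$ by replacing the core with the three strips
\[
\big\{\big(t,\,r\,\omega_j(t,\sigma(t))\big):\ 0\le r\le\sigma(t)\big\},\qquad j=1,2,3,
\]
which extend the wings to $L$. In $\{|y|\le\kappa t\}$, the set $E^\flat$ is a biLipschitz image of the corresponding part of $Y$. Elsewhere (R) applies. So $E^\flat$ is uniformly retractable in balls $B(x,c|x|)$, and its blow-up limit at $0$ is $X$. Lemma~\ref{lcone} gives a Lipschitz retraction $R^\flat:B(0,a)\to E^\flat$.

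We define $\Psi:E^\flat\to E$ near $0$. It is the identity off the strips, on their outer edges, and on $L$. Over an endpoint $t$ of a box, it sends the segment of the $j$-th strip, at constant speed, to the arc of $K_t$ with the same ends. The part of the strip over a box $I$ is uniformly biLipschitz to a square of side $|I|$, and on its boundary $\Psi$ is a $C$-Lipschitz parameterization of $\gamma_I^j$. Proposition~\ref{pfill} extends it to a $C$-Lipschitz map into $E$.

The map $\Psi-\id$ is $C$-Lipschitz on each of these pieces, is bounded by $C\sigma(t)$, and vanishes on the two long edges of each strip. Hence $\Psi$ is Lipschitz.

The map $\Phi_0=\Psi\circ R^\flat$ sends $B(0,a)$ into $E$. In that ball it fixes $L$ and the points of $E$ outside the core, and $|\Phi_0-\id|\le C_2\sigma(t)$ on $K_t$. It remains to return to the identity. By Lemma~\ref{lclean}, there is $t_1\in(0,a/2)$ which is either a zero of $\sigma$ or an $M$-clean point, with $M=10(C_2+1)$.

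Put $\Phi=\Phi_0$ on a ball around $0$ of radius much smaller than $t_1$, and on $K_t$ for $t\le t_1-\sigma(t_1)$. Put $\Phi=\id$ on $K_t$ for $t\ge t_1$, and on $E$ outside the core. If $\sigma(t_1)>0$, on the remaining slices we interpolate linearly in $t$ between $\Phi_0$ and the identity, and compose with a retraction of $B(x_{t_1},M\sigma(t_1))$ onto $E$. If $\sigma(t_1)=0$ the two definitions already match, because $|\Phi_0-\id|\le C_2|t-t_1|$ on $K_t$. In both cases $\Phi$ is Lipschitz on the union of $E$ and the small ball, takes its values in $E$, and fixes $E\cap\Gamma$. Extend it to $\R^n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t1}]
Cover $\Gamma'$ by finitely many of the open neighborhoods of Lemma~\ref{llocal}, and let $\Phi'$ be the composition of the corresponding maps. Each of them fixes $\Gamma'$ and maps $E$ into $E$. By continuity, $\Phi'$ therefore sends an open neighborhood $O$ of $\Gamma'$ into $E$.

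The function $\tau$ is positive on the compact set $E\sm O$. So the map $R$ of \eqref{5a5} sends a neighborhood of $E\sm O$ into $E$. Since it fixes $E$, it also sends a neighborhood of $E\cap O$ into $O$. Thus $\psi=\Phi'\circ R$ sends a neighborhood of $E$ into $E$. It fixes $E\cap\Gamma$, so it satisfies \eqref{2a3}. Lemma~\ref{l2}(i) gives a competitor $F$ with $\H^2(F\sm E)=0$, and then $J(F)\le J(E)\le m_0$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c1}]
Let $g_0:\Sigma\to\R^n$ be a Lipschitz extension of $\gamma$ that is constant on the fibers of a collar of $\d\Sigma$. Let $d$ be the distance to $\d\Sigma$, and $\iota$ a smooth embedding of $\Sigma$ in some $\R^k$. Then $(g_0,d,d\,\iota)$ is a biLipschitz embedding of $\Sigma$ in $\R^{n+1+k}$. Its image $E_0$ meets $\Gamma\times\{0\}$ exactly along the image of $\d\Sigma$. By Tietze's theorem, every map $g$ in the statement is the endpoint of a sliding deformation of $E_0$. Apply Theorem~\ref{t1} with $f=1$, and compose the minimizing deformation with the orthogonal projection on $\R^n$.
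\end{proof}

\section{Variants, and the case that remains}\label{S10}

The proof gives the following more general statement.

\begin{thm}\label{t10}
Let $\Gamma$ and $J$ be as in Section~\ref{S1}, and let $E_0$ be any compact set. Then $m_0$ is attained in $\cE$ in each of the following cases.

{\rm(a)} There is an integer $m$ with the following property. Every open set $O\supset E_0$ contains a locally connected compact set $P\supset E_0$ such that, for each component of $P$, the image of its fundamental group in $\pi_1(O)$ lies in a subgroup with $m$ generators.

{\rm(b)} No blow-up limit of $E$ at a point of $\Gamma'$ has a triple pole.

{\rm(c)} $f=1$, and for each $x\in\Gamma$ the radial projection of $\Gamma\sm\{x\}$ on $\d B(x,1)$ has length less than $3\pi$, counted with multiplicity.
\end{thm}

Case (a) contains \eqref{1a1}, and also covers sets that are not locally connected, such as all cell-like sets. Case (b) is the situation that good access ensures in \cite{DL}.

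\begin{proof}
In case (a), extend the map $\varphi:E_0\to\Xi^2$ of Section~\ref{S7} to an open set $O$. Finish the argument on the components of $P$, taking for $H$ the image of the given subgroup. In case (b), Sections \ref{S6}--\ref{S8} are not needed.

For (c) we use the exterior cone argument of \cite{EWW}. Let $x\in\Gamma'$ and $v(r)=\H^2(E\cap B(x,r))$. Let $\lambda(r)$ be the length of the radial projection of $\Gamma\cap B(x,r)$, and $k(r)=\int_0^r\frac{s^2}2\,d\lambda(s)$. Replacing $E$ in $B=B(x,r)$ by the cone over $(E\cap\d B)\cup(\Gamma\cap\overline B)$ gives a spanning set. So \eqref{2a4} yields $v\le rv'/2+k$ for almost every $r$. It follows that $r^{-2}(v+r^2\lambda/2-k)$ is nondecreasing. The density at $x$ is therefore at most $\lambda(\infty)/2\pi<3/2$, and we are in case (b).
\end{proof}

Apart from Proposition~\ref{pdefect}, the whole argument is valid for every compact $E_0$. So the only possible obstruction to existence is a sequence of defects that accumulates at a point of $\Gamma'$. We know no example of a defect, but we cannot exclude that an initial set with infinitely many handles produces infinitely many of them.

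\end{document}
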